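\documentclass[10pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[capitalize,nameinlink,noabbrev,nosort]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Conj}{\mathrm{Conj}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[Character table sums and nilpotent subgroups]
{How close to nilpotent is a finite group with a large character table sum?}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Solomon showed that the entries of the character table of a finite group $G$ add up to at most $|G|$, and that this value is reached precisely by the nilpotent groups of class at most two. We prove a stability version of his theorem with polynomial bounds. If the sum is at least $|G|/K$, then $G$ has a characteristic nilpotent subgroup of class at most $c$ and index at most $K^C$, where $c$ and $C$ are absolute constants.

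The character degree sum and the character table sum begin a sequence of weighted column sums. After division by $|G|$, the $k$th of these is polynomially equivalent to the probability $d_k(G)$ that a random commutator of length $k+1$ is trivial. Our main theorem covers every $k$: a finite group has a characteristic nilpotent subgroup of class at most $c_k$ and index at most $d_k(G)^{-C_k}$. The proof rests on a way of averaging normal subgroups that respects commutators.
\end{abstract}

\maketitle

\section{Introduction}

The sum $s(G)$ of the entries in the character table of a finite group $G$ counts, with multiplicity, the irreducible constituents of the conjugation representation. The sum $\Gamma_e(G)$ of the first column does the same for the regular representation. Solomon~\cite{Solomon} proved that $s(G)\le |G|$, with equality exactly when $G$ is nilpotent of class at most two. Similarly $\Gamma_e(G)\le |G|$, with equality exactly when $G$ is abelian. Ayyer, Dey and Paul~\cite{ADP} compared the sizes of these two sums, chiefly for reflection groups. Here we consider arbitrary finite groups, and ask what structure is forced when one of the sums is within a factor $K$ of its maximum.

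The two sums belong to a single sequence. Write $[x,y]=x^{-1}y^{-1}xy$, and let longer commutators be left-normed. Random elements are uniform and independent unless we say otherwise. For $u\in G$ and $j\ge0$, put
\[
f_j(u)=\P\bigl([u,x_1,\dots,x_j]=1\bigr),
\]
so that $f_0$ is the indicator function of the identity. Let $\Gamma_C$ be the sum of the column indexed by the conjugacy class $C$. For $k\ge1$, define
\[
s_k(G)=\sum_{C\in\Conj(G)}|C|\,f_{k-1}(C)\,\Gamma_C
\qquad\text{and}\qquad
d_k(G)=\P\bigl([x_0,x_1,\dots,x_k]=1\bigr).
\]
Then $s_1(G)=\Gamma_e(G)$, and $s_2(G)=s(G)$ because $f_1(C)=1/|C|$. We show in \cref{prop:sums} that
\begin{equation}\label{eq:sandwich}
d_k(G)\le \frac{s_k(G)}{|G|}\le \sqrt{d_k(G)}.
\end{equation}
Our question is therefore the quantitative structure problem for groups with large $d_k(G)$, which are known as probabilistically nilpotent groups.

For $k=1$, Neumann~\cite{Neumann} proved that $G$ has a normal subgroup whose index and derived subgroup are bounded in terms of $d_1(G)$. Guralnick and Robinson~\cite{GR} bounded the index of the Fitting subgroup by $d_1(G)^{-2}$. For general $k$, Shalev~\cite{Shalev} found a nilpotent subgroup of class at most $k$ whose index is bounded in terms of $k$, $d_k(G)$ and the number of generators of $G$. A description that does not involve the number of generators was asked for in \cite{Shalev} and \cite[Question~1.10]{MTVV}. Eberhard and Shumyatsky~\cite{ES} gave one for $k=2$. They found a subgroup of class at most four whose index is bounded in terms of $d_2(G)$, and showed that class three does not suffice. They did not obtain a polynomial bound, and they left $k\ge3$ open.

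We obtain a polynomial bound for every $k$.

\begin{theorem}\label{thm:main}
For every $k\ge1$ there are constants $c_k$ and $C_k$ such that every finite group $G$ has a characteristic nilpotent subgroup $H$ of class at most $c_k$ with
\[
|G:H|\le d_k(G)^{-C_k}\le\left(\frac{|G|}{s_k(G)}\right)^{2C_k}.
\]
\end{theorem}

The point of the theorem is the polynomial dependence, which to our knowledge is new for each $k\ge2$. The case $k=2$ is the promised stability version of Solomon's theorem.

\begin{corollary}\label{cor:table}
There are absolute constants $c$ and $C$ with the following property. If $s(G)\ge |G|/K$, then $G$ has a characteristic nilpotent subgroup of class at most $c$ and index at most $K^C$.
\end{corollary}

In the other direction, if $G$ has a nilpotent subgroup of class at most $k$ and index $m$, then clearly $d_k(G)\ge m^{-(k+1)}$. The affine groups $\mathbb F_p\rtimes\mathbb F_p^\times$ thus show that no bound better than a polynomial is possible in \cref{thm:main}. The same remark gives a purely structural consequence.

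\begin{corollary}\label{cor:CD}
A finite group with a nilpotent subgroup of class at most $k$ and index $m$ has a characteristic nilpotent subgroup of class at most $c_k$ and index at most $m^{(k+1)C_k}$.
\end{corollary}

Chermak and Delgado~\cite{CD} proved a sharper statement for abelian subgroups, and Vdovin~\cite{Vdovin} proved a version with no control of the class.

We do not determine the least admissible $c_k$. Our value is an iterated exponential in $k$. In particular, \cref{cor:table} does not contain the theorem of \cite{ES}, and we do not know whether it holds with $c=4$. The classification of finite simple groups is used only to bound the index of the solvable radical.

The article is organized as follows. \cref{sec:char} relates column sums to commutators, and \cref{sec:avg} constructs averages of subgroups. In \cref{sec:solv} we treat solvable groups of bounded derived length, with a class that depends on the derived length. We remove this dependence in \cref{sec:nilp}, using a result on Lie rings from \cref{sec:lie}. The proof of \cref{thm:main} is completed in \cref{sec:all}.

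All groups, modules and rings are finite. The \emph{log-index} of $H\le G$ is $\log|G:H|$, and we put
\[
\delta_k(G)=-\log d_k(G).
\]
The lower central series is $G=\gamma_1(G)\ge\gamma_2(G)=G'\ge\cdots$. We write $[A,{}_\ell J]$ for $[A,J,\dots,J]$ with $\ell$ copies of $J$. The symbol $O_{a,b}(r)$ stands for a quantity at most $Cr$, where $C$ depends only on $a$ and $b$.

\section{Column sums and commutators}\label{sec:char}

\begin{lemma}\label{lem:mu}
For each $j\ge0$ there is a probability distribution $\mu_j$ on $\Irr(G)$ such that $f_j=\sum_\chi\mu_j(\chi)\,\chi/\chi(1)$.
\end{lemma}

\begin{proof}
Take $\mu_0(\chi)=\chi(1)^2/|G|$. Schur's lemma gives $\E_x\,\chi([u,x])=|\chi(u)|^2/\chi(1)$. Since $f_{j+1}(u)=\E_x f_j([u,x])$, we get
\begin{equation}\label{eq:rec}
f_{j+1}=\sum_\chi\mu_j(\chi)\,\frac{\chi\ov\chi}{\chi(1)^2}.
\end{equation}
This is a nonnegative combination of irreducible characters, and its value at the identity is $1$.
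\end{proof}

\begin{proposition}\label{prop:sums}
The inequalities \eqref{eq:sandwich} hold. In particular $s_k(G)\le|G|$, with equality if and only if $G$ is nilpotent of class at most $k$.
\end{proposition}

\begin{proof}
The column sums are the values of $\sum_\psi\ov\psi$, and $d_k(G)$ is the mean of $f_k$. Orthogonality and \eqref{eq:rec} give
\[
\frac{s_k(G)}{|G|}=\sum_\chi\frac{\mu_{k-1}(\chi)}{\chi(1)},
\qquad
d_k(G)=\sum_\chi\frac{\mu_{k-1}(\chi)}{\chi(1)^2}.
\]
Now use $\chi(1)\ge1$ and the Cauchy--Schwarz inequality.
\end{proof}

Recall that a function $g$ on a group is \emph{positive definite} if the matrix $(g(yx^{-1}))_{x,y}$ is positive semidefinite. Equivalently, $g(x)=\langle\pi(x)\xi,\xi\rangle$ for a unitary representation $\pi$ and a vector $\xi$. The mean of $g$ over a subgroup $H$ is the squared length of the projection of $\xi$ onto the $H$-fixed vectors. Hence this mean can only increase when $H$ shrinks. Taking a tensor product shows that $\E(gg')\ge(\E g)(\E g')$ for positive definite $g$ and $g'$.

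\begin{lemma}\label{lem:pos}
Let $u,v\in G$, and let $H_0,H_1,\dots$ be subgroups of $G$.
\begin{enumerate}
\item The function $f_j$ is a positive definite class function, and $f_j(uv)\ge f_j(u)f_j(v)$.
\item If $x_i$ is uniform in $H_i$ for each $i$, then
\[
\P([u,x_1,\dots,x_j]=1)\ge f_j(u)\qquad\text{and}\qquad\P([x_0,\dots,x_k]=1)\ge d_k(G).
\]
\item If $S$ is a quotient of a subgroup of $G$, then $\delta_k(S)\le\delta_k(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) follows from \cref{lem:mu}. The function $g_u(x)=f_j([u,x])$ is then positive definite as well, because $g_u(yx^{-1})=f_j((u^x)^{-1}u^y)$. The inequality in (1) is clear for $j=0$. If it holds for $j$, then the identity $[uv,x]=[u,x]^v[v,x]$ gives
\[
f_{j+1}(uv)\ge\E(g_ug_v)\ge f_{j+1}(u)f_{j+1}(v).
\]
The mean of $g_u$ over any subgroup is at least $f_{j+1}(u)$, so the first inequality of (2) follows by induction on $j$. Averaging $f_k$ over $H_0$ gives the second. Part (3) follows from (2) for subgroups, and is obvious for quotients.
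\end{proof}

\begin{theorem}[{\cite[Theorem 1.21]{MTVV}}]\label{thm:super}
If $N\trianglelefteq G$, then $\delta_k(N)+\delta_k(G/N)\le\delta_k(G)$.
\end{theorem}

Call a function on a group a \emph{mixture} if it is a convex combination of indicator functions of subgroups. The idea behind the first part of the next lemma is taken from Lampert~\cite{Lampert}. For vector spaces, the second part is due to Lovett~\cite{Lovett}.

\begin{lemma}\label{lem:mix}
\leavevmode
\begin{enumerate}
\item If $g$ is a mixture on a group $X$ with mean at least $e^{-r}$, then $X$ has a subgroup $H$ with
\[
\log|X:H|+\E_{x\in H}\log\frac1{g(x)}\le2r.
\]
\item If $\Phi_1,\dots,\Phi_m$ are multi-additive maps on the same product of abelian groups, then
\[
\P(\Phi_1=0,\dots,\Phi_m=0)\ge\prod_i\P(\Phi_i=0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=\E_\omega 1_{H_\omega}$, and condition the pair $(\omega,x)$ on the event $x\in H_\omega$. Given $\omega$, the element $x$ is then uniform in $H_\omega$. The conditional expectations of $|X:H_\omega|$ and of $1/g(x)$ are both at most $e^r$. By Jensen's inequality, some $H_\omega$ satisfies (1).

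The index of an intersection of subgroups is at most the product of their indices. So the mean of a product of mixtures is at least the product of their means. The indicator function of $\Phi_i=0$ is a mixture in each variable, and remains so after some of the other variables are averaged out. Averaging out the variables one at a time gives (2).
\end{proof}

\section{Averages of subgroups}\label{sec:avg}

Let $\N$ be a family of normal subgroups of a group $X$ that contains $1$ and $X$ and is closed under products and intersections. We will use three such families: the normal subgroups of a group, the submodules of a module, and the additive subgroups of a Lie ring.

A \emph{bracket} is a map $\N_1\times\N_2\to\N_3$ between such families that preserves products, including the empty product, in each variable. The examples are the commutator of two normal subgroups, the commutator of a submodule with a normal subgroup of the acting group, and the additive span of the Lie brackets of two additive subgroups.

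For $A,B\in\N$, define the \emph{excess} of $A$ over $B$ by $\ex(A,B)=\log|AB:B|$. It increases with $A$, decreases with $B$, and satisfies
\[
\ex(A,D)\le\ex(A,B)+\ex(B,D),\qquad \ex(A,B\cap D)\le\ex(A,B)+\ex(A,D).
\]
A \emph{random subgroup} is an $\N$-valued random variable on a finite probability space.

\begin{proposition}\label{prop:avg}
To every random subgroup $A$ one can attach an increasing family $\ov A_t\in\N$, $0\le t<1$, depending only on the distribution of $A$, with the following properties.
\begin{enumerate}
\item If $A$ is constant, then $\ov A_t=A$. An automorphism of $X$ that preserves $\N$ and the distribution of $A$ preserves each $\ov A_t$.
\item If $A\le B$ always, then $\ov A_t\le\ov B_t$. If $[A,B]\le D$ always, then $[\ov A_s,\ov B_t]\le\ov D_{s+t}$ whenever $s+t<1$.
\item If $t>0$ and $s+t<1$, then $\ex(\ov A_s,\ov B_{s+t})\le t^{-1}\,\E\ex(A,B)$. In particular,
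\[
\log|X:\ov B_t|\le t^{-1}\,\E\log|X:B|.
\]
\end{enumerate}
\end{proposition}

Part (2) extends to iterated brackets by induction, with the parameters adding up. For a constant subgroup we may use the parameter $0$. The random subgroups in (2) may be dependent in any way, although their averages see only their individual distributions. All our applications exploit this freedom.

The average will be a barycenter in a space of filtrations. That this space has nonpositive curvature is known~\cite{Cornut,CCHO}, and the convexity argument for barycenters is standard~\cite{Sturm}. We prove what we need.

A \emph{filtration} is an increasing right-continuous family $(F_t)_{t\ge0}$ in $\N$ with $F_t=X$ for $t\ge1$. We identify $A\in\N$ with the filtration that equals $A$ for $t<1$. Given filtrations $F$ and $F'$, let $m$ be the finitely supported measure on $[0,1]^2$ with
\[
m([0,s]\times[0,t])=\log|F_s\cap F'_t|.
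\]
It is nonnegative. Indeed, writing $F_{s-}$ for the left limit, with $F_{0-}=1$, its atom at $(s,t)$ is the log-index of $(F_{s-}\cap F'_t)(F_s\cap F'_{t-})$ in $F_s\cap F'_t$. Put
\begin{align*}
v(F)&=\int_0^1\log|F_s|\,ds=\int(1-s)\,dm,\\
\langle F,F'\rangle&=\int_0^1\!\!\int_0^1\log|F_s\cap F'_t|\,ds\,dt=\int(1-s)(1-t)\,dm,\\
\Delta(F,F')&=\langle F,F\rangle+\langle F',F'\rangle-2\langle F,F'\rangle=\int(s-t)^2\,dm.
\end{align*}
If $\Delta(F,F')=0$, then $m$ is supported on the diagonal, and so $F=F'$. For $0<\theta<1$, the \emph{interpolation} of $F$ and $F'$ is given by
\[
F^\theta_u=\prod_{(1-\theta)s+\theta t\le u}(F_s\cap F'_t),\qquad s,t\in[0,1].
\]

\begin{lemma}\label{lem:cat}
The family $F^\theta$ is a filtration, and $v(F^\theta)=(1-\theta)v(F)+\theta v(F')$. For every filtration $E$,
\begin{equation}\label{eq:cat}
\Delta(F^\theta,E)\le(1-\theta)\Delta(F,E)+\theta\Delta(F',E)-\theta(1-\theta)\Delta(F,F').
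\end{equation}
\end{lemma}

\begin{proof}
Fix $u$. Let $s_1<s_2<\cdots$ be the jumps of $F$ with $(1-\theta)s_i\le u$. Let $t_i\le1$ be maximal with $(1-\theta)s_i+\theta t_i\le u$. Then $t_1\ge t_2\ge\cdots$ and $F^\theta_u=\prod_i(F_{s_i}\cap F'_{t_i})$. The $i$th factor meets the product of the earlier ones in exactly $F_{s_i-}\cap F'_{t_i}$, so it adds $m(\{s_i\}\times[0,t_i])$ to the logarithm of the order. Therefore
\[
\log|F^\theta_u|=m\{(s,t):(1-\theta)s+\theta t\le u\}.
\]
This shows that $F^\theta$ is a filtration. It also gives the formula for $v(F^\theta)$, together with
\[
\langle F^\theta,F^\theta\rangle=(1-\theta)\langle F,F\rangle+\theta\langle F',F'\rangle-\theta(1-\theta)\Delta(F,F').
\]
Next fix $t$, and consider the filtrations $F\cap E_t$ and $F'\cap E_t$ of the group $E_t$. Their interpolation is contained in $F^\theta\cap E_t$. Applying the formula for $v$ to them and integrating over $t$, we obtain
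\[
\langle F^\theta,E\rangle\ge(1-\theta)\langle F,E\rangle+\theta\langle F',E\rangle.
\]
The last two displays give \eqref{eq:cat}.
\end{proof}

\begin{proof}[Proof of \cref{prop:avg}]
A filtration is specified by a maximal chain in $\N$ and the times in $[0,1]$ at which the members of the chain are reached. Every sequence of filtrations thus has a subsequence with constant chain and convergent times. The functions $v$ and $\Delta$ are continuous along such sequences. Hence $\E\,\Delta(F,A)$ attains its minimum at some filtration $F=\ov A$. The minimizer is unique by \eqref{eq:cat}, and this proves (1).

Consider a finite product of spaces of filtrations and compact intervals. On an interval we use linear interpolation and $\Delta(x,y)=(x-y)^2$. On the product we add the functions $\Delta$, so that \eqref{eq:cat} still holds. For a random point $R$ of the product, $\E\,\Delta(\cdot,R)$ is minimized by the coordinatewise average $\ov R$.

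We claim that \emph{a closed set $\mathcal K$ that is stable under interpolation and always contains $R$ also contains $\ov R$}. Let $P\in\mathcal K$ minimize $\Delta(P,\ov R)$. The interpolation of $P$ and $R$ lies in $\mathcal K$, so
\[
\Delta(P,\ov R)\le(1-\theta)\Delta(P,\ov R)+\theta\Delta(R,\ov R)-\theta(1-\theta)\Delta(P,R).
\]
Letting $\theta\to0$ gives $\Delta(P,\ov R)+\Delta(P,R)\le\Delta(R,\ov R)$. Take expectations. The minimality of $\ov R$ forces $\Delta(P,\ov R)=0$, which proves the claim.

For (2), let $\mathcal K$ consist of the triples of filtrations with $[F_s,F'_t]\le F''_{s+t}$ for all $s,t\ge0$. It contains $(A,B,D)$, and it is closed by right-continuity. For two of its members $(F,F',F'')$ and $(E,E',E'')$, we have
\[
[F_s\cap E_{s'},\,F'_t\cap E'_{t'}]\le F''_{s+t}\cap E''_{s'+t'}.
\]
Since the bracket preserves products, $\mathcal K$ is stable under interpolation, and the claim applies. It applies in the same way to the pairs with $F_t\le F'_t$ for all $t$.

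For (3), apply the claim to the graph of $v$ to get $v(\ov B)=\E\log|B|$. Let $D=AB$. For $s\le u\le s+t$, we have $\ov A_s\le\ov D_u$ and $\ov B_u\le\ov D_u\cap\ov B_{s+t}$. So $\ex(\ov A_s,\ov B_{s+t})\le\log|\ov D_u:\ov B_u|$. Integrating over $u$ gives
\[
t\,\ex(\ov A_s,\ov B_{s+t})\le v(\ov D)-v(\ov B)=\E\ex(A,B).
\]
The last assertion is the case $A=X$ and $s=0$.
\end{proof}

With a weaker bound on the index, the following consequence is due to Khukhro and Makarenko~\cite{KM}.

\begin{corollary}\label{cor:char}
If $G$ has a normal nilpotent subgroup $N$ of class at most $c$ and log-index $x$, then it has a characteristic one of class at most $c$ and log-index at most $(c+2)x$.
\end{corollary}

\begin{proof}
Let $A$ be the image of $N$ under a random automorphism of $G$, and take $\ov A_{1/(c+2)}$.
\end{proof}

\section{Solvable groups of bounded derived length}\label{sec:solv}

Let $A$ be a right module for a group $Q$. For an additive subgroup $B\le A$ and $k\ge0$, put
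\[
\|B\|_k=-\log\P\bigl(b(x_1-1)\cdots(x_k-1)=0\bigr),\qquad b\in B,\ x_i\in Q.
\]
Thus $\|B\|_0=\log|B|$. In general, $\exp(-\|B\|_k)$ is the mean over $B$ of the function $f_k$ of the group $A\rtimes Q$. By \cref{lem:pos}, the quantity $\|B\|_k$ does not increase when $B$ or $Q$ is replaced by a subgroup, and
\begin{equation}\label{eq:norm}
\|B+B'\|_k\le\|B\|_k+\|B'\|_k,\qquad \|Bx\|_k=\|B\|_k\quad(x\in Q).
\end{equation}
Clearly it does not increase in a quotient module either.

\begin{proposition}\label{prop:module}
For all $e,k\ge0$ there is an integer $\ell(e,k)\ge1$ with the following property. Let $Q$ be nilpotent of class at most $e$, and let $A$ be a $Q$-module with $\|A\|_k\le r$. Then $Q$ has a normal subgroup $J$ of log-index $O_{e,k}(r)$ with $[A,{}_{\ell(e,k)}J]=0$.
\end{proposition}

\begin{proof}
We use induction on $k$, and for fixed $k$ induction on $e$. The case $e=0$ is trivial, so let $e\ge1$. The commutator $[x_1,\dots,x_e]$ is central in $Q$ and multiplicative in each variable. In particular, $\gamma_e(HQ')=\gamma_e(H)$ for every subgroup $H$.

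We begin with an observation. Suppose that $Q_1\trianglelefteq Q$ has log-index $O_{e,k}(r)$, and that $\gamma_e(Q_1)$ acts trivially on a subquotient $M$ of the $Q$-module $A$. Put $\ell'=\ell(e-1,k)$. The induction on $e$ gives $J_0\trianglelefteq Q_1$ of log-index $O_{e,k}(r)$ with $[M,{}_{\ell'}J_0]=0$. Every $Q$-conjugate of $J_0$ has the same properties. Average a random conjugate among the normal subgroups of $Q_1$, with parameter $1/(\ell'+1)$. We obtain
\begin{equation}\label{eq:obs}
J_1\trianglelefteq Q\quad\text{with}\quad\log|Q:J_1|=O_{e,k}(r)\quad\text{and}\quad[M,{}_{\ell'}J_1]=0.
\end{equation}

First let $k=0$, so that $\log|A|\le r$. For $a\in A$, define the normal subgroups
\[
X(a)=C_Q(a)Q',\qquad Y(a)=C_Q(a)\cap\gamma_e(Q).
\]
Then $\log|Q:X(a)|\le r$ and $\gamma_e(X(a))\le Y(a)$. Regard $X$ and $Y$ as random subgroups, with $a$ uniform in $A$. The subgroup $Q_1=\ov X_{1/(3e)}$ has log-index at most $3er$, and $Z=\gamma_e(Q_1)$ lies in $\ov Y_{1/3}$.

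Fix $b\in A$, and let $B$ be the submodule it generates. The subgroups $Y(a)$ and $Y(b-a)$ are central, and $b=a+(b-a)$. Hence
\[
[B,Y(a),Y(b-a)]=0.
\]
Both random subgroups here have the distribution of $Y$, so $[B,\ov Y_{1/3},\ov Y_{1/3}]=0$. As $b$ was arbitrary, $[A,Z,Z]=0$. Apply \eqref{eq:obs} to $[A,Z]$ and to $A/[A,Z]$, and intersect the two subgroups obtained. This settles the case $k=0$, with $\ell(e,0)=2\ell'$.

Now let $k\ge1$. For $x\in Q$, put $\nu(x)=\|A(x-1)\|_{k-1}$. The mean of $\exp(-\nu)$ over $Q$ is $\exp(-\|A\|_k)$. We claim that $\exp(-\nu)$ is a mixture. For fixed $T=(x_2-1)\cdots(x_k-1)$,
\[
\P_a\bigl(a(x-1)T=0\bigr)=\frac1{|A(x-1)T|}.
\]
This is the proportion of characters $\lambda$ of $A$ for which $x$ fixes the character $a\mapsto\lambda(aT)$. Stabilizers are subgroups, so the claim follows. By \cref{lem:mix}(1), there is $H\le Q$ with
\[
\log|Q:H|+\E_{h\in H}\,\nu(h)\le2r.
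\]

We have $A(xy-1)\le A(x-1)y+A(y-1)$, $A(x^{-1}-1)=A(x-1)$ and $A(x^y-1)=A(x-1)y$. So \eqref{eq:norm} gives $\nu([x,y])\le2\nu(x)$. Let $z=[h_1,\dots,h_e]$ for random $h_i\in H$. Then $\E\,\nu(z)\le2^er$. Since $z$ is central, $A(z-1)$ is a submodule. Put $\ell=\ell(e,k-1)$. For each value of $z$, the induction on $k$ gives $J(z)\trianglelefteq Q$ with
\[
\log|Q:J(z)|=O_{e,k}(\nu(z)),\qquad[A(z-1),{}_\ell J(z)]=0.
\]
Let $J_2$ be the average of the random subgroup $J(z)$ with parameter $1/(2^e\ell+1)$. Its log-index is $O_{e,k}(r)$.

Fix $b_1,\dots,b_e\in H$, and put $w=[b_1,\dots,b_e]$. Write $b_i=h_i\cdot(h_i^{-1}b_i)$ and expand the commutator. This expresses $w$ as a product $z_1\cdots z_{2^e}$ of random elements, each with the distribution of $z$. Then $A(w-1)\le\sum_iA(z_i-1)$, and each summand is a submodule. Hence
\[
[A(w-1),{}_\ell J(z_1),\dots,{}_\ell J(z_{2^e})]=0.
\]
By \cref{prop:avg}(2), we get $[A(w-1),{}_{2^e\ell}J_2]=0$.

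Let $Q_1=HQ'$ and $Z=\gamma_e(Q_1)=\gamma_e(H)$. The elements $w$ generate $Z$, so $[[A,Z],{}_{2^e\ell}J_2]=0$. Take $J_1$ as in \eqref{eq:obs} for $M=A/[A,Z]$. Then $J=J_1\cap J_2$ has the required properties, with $\ell(e,k)=\ell'+2^e\ell$.
\end{proof}

\begin{proposition}\label{prop:solv}
For all $d,k\ge1$ there is an integer $c(d,k)\ge1$ such that every solvable group $G$ of derived length at most $d$ has a characteristic nilpotent subgroup of class at most $c(d,k)$ and log-index $O_{d,k}(\delta_k(G))$.
\end{proposition}

\begin{proof}
Take $c(1,k)=1$. For $d>1$, let $A=G^{(d-1)}$ and $e=c(d-1,k)$. By induction, $G/A$ has a characteristic subgroup $H/A$ of class at most $e$ and log-index $O_{d,k}(\delta_k(G))$. The abelian group $A$ is an $H/A$-module, and $\|A\|_k\le\delta_k(G)$ by \cref{lem:pos}(2). Let $J/A$ be the subgroup given by \cref{prop:module}. Then $J$ is normal in $H$ and has class at most $e+\ell(e,k)$. Now apply \cref{cor:char} to $H$.
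\end{proof}

\section{Lie rings}\label{sec:lie}

Let $L$ be a Lie ring. In this section, a subgroup means an additive subgroup. We show that if long brackets vanish with large probability, then $L$ is solvable up to small errors. The number of steps will depend only on the length of the brackets.

A \emph{descent} of depth $d$ and cost $x$ is a sequence of subgroups $B_0,\dots,B_d$ with
\[
\ex(L,B_0)\le x,\qquad\ex([B_{s-1},B_{s-1}],B_s)\le x\quad(1\le s\le d).
\]
We then call $B_d$ \emph{$(d,x)$-accessible}. Putting $L$ in front of the sequence shows that $B_d$ is also $(d+1,x)$-accessible.

\begin{lemma}\label{lem:descent}
\leavevmode
\begin{enumerate}
\item The intersection of a $(d,x)$-accessible and a $(d,y)$-accessible subgroup is $(d,x+y)$-accessible.
\item Let $K$ be $(d,x)$-accessible. Suppose that the subgroups $X_0,\dots,X_m$ satisfy $\ex(L,X_0)\le x$ and
\[
\ex([X_{j-1}\cap K,X_{j-1}\cap K],X_j)\le x\qquad(1\le j\le m).
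\]
Then $X_m$ is $(d+m,(m+1)x)$-accessible.
\item Let $B_0,\dots,B_d$ be a random descent of expected cost $x$, and let $0<t<1$. Put $t_s=3^{s-d}t$. Then the subgroups $(\ov{B_s})_{t_s}$ form a descent of cost $3^dx/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), intersect the two descents term by term.

In (2), the subgroup $X_0$ is $(d,x)$-accessible. If $X_{j-1}$ is $(d+j-1,jx)$-accessible, then $X_{j-1}\cap K$ is $(d+j-1,(j+1)x)$-accessible by (1). Append $X_j$ to its descent.

For (3), \cref{prop:avg}(2) shows that the bracket of $(\ov{B_{s-1}})_{t_{s-1}}$ with itself lies in the average of $[B_{s-1},B_{s-1}]$ with parameter $2t_{s-1}$. By \cref{prop:avg}(3), the excess of this average over $(\ov{B_s})_{3t_{s-1}}$ is at most $x/t_{s-1}$. Likewise, $(\ov{B_0})_{t_0}$ has log-index at most $x/t_0$.
\end{proof}

The inclusion \eqref{eq:DV} in the next proof is a finite substitute for the argument with generic stabilizers used by Duflo and Vergne~\cite{DV}.

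\begin{lemma}\label{lem:level}
Let $i\ge0$, and let $U$ be a subgroup of $L$ with
\[
\P([u,x_1,\dots,x_i]=0)\ge e^{-r},\qquad u\in U,\ x_j\in L.
\]
Then there are a $\bigl(\binom i2,O_i(r)\bigr)$-accessible subgroup $K$ and subgroups $U_0,\dots,U_i$ such that $U_i=0$ and
\[
\ex(U,U_0)=O_i(r),\qquad\ex([U_{j-1},K],U_j)=O_i(r)\quad(1\le j\le i).
\]
\end{lemma}

\begin{proof}
If $i=0$, then $\log|U|\le r$, and we take $K=L$ and $U_0=0$. Let $i\ge1$, and put
\[
r(u)=-\log\P([u,x_1,\dots,x_i]=0).
\]
The function $e^{-r(u)}$ is a mixture on $U$. So \cref{lem:mix}(1) gives $V\le U$ with $\ex(U,V)+\E_{u\in V}\,r(u)\le2r$.

For $u\in V$, let $T(u)=[u,L]$ and $C(u)=\{x\in L:[u,x]=0\}$. The subgroup $T(u)$ satisfies the hypothesis with $i-1$ and $r(u)$ in place of $i$ and $r$. By induction, we obtain an accessible subgroup $M(u)$ and subgroups $W_0(u),\dots,W_{i-1}(u)=0$ with
\begin{equation}\label{eq:ind}
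\ex(T(u),W_0(u))=O_i(r(u)),\qquad\ex([W_{j-1}(u),M(u)],W_j(u))=O_i(r(u)).
\end{equation}

We first show that $C(u)$ is accessible. Put $X_j=\{x:[u,x]\in W_j(u)\}$, so that $X_{i-1}=C(u)$ and $\ex(L,X_0)=O_i(r(u))$. For $x,y\in X_{j-1}\cap M(u)$, the Jacobi identity gives
\[
[u,[x,y]]=[[u,x],y]-[[u,y],x]\in[W_{j-1}(u),M(u)].
\]
Together with \eqref{eq:ind}, this verifies the hypothesis of \cref{lem:descent}(2). As $\binom{i-1}2+i-1=\binom i2$, the subgroup $C(u)$ is $\bigl(\binom i2,O_i(r(u))\bigr)$-accessible.

Now let $u$ be uniform in $V$, and let $t=1/(2i+1)$. By parts (3) and (1) of \cref{lem:descent}, the subgroup $K=\ov C_t\cap\ov M_t$ is $\bigl(\binom i2,O_i(r)\bigr)$-accessible.

Fix $v\in V$. If $x\in C(u)$, then $[v,x]=[v-u,x]$. Hence $[\mathbb Zv,C(u)]\le T(v-u)$, and $v-u$ is again uniform in $V$. So $[\mathbb Zv,\ov C_t]\le\ov T_t$. As $v$ was arbitrary,
\begin{equation}\label{eq:DV}
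[V,\ov C_t]\le\ov T_t.
\end{equation}

Put $U_0=V$, and $U_j=(\ov{W_{j-1}})_{2jt}$ for $1\le j\le i$. Then $U_i=0$, because $W_{i-1}$ is the constant $0$ and $2it<1$. By \eqref{eq:DV}, \eqref{eq:ind} and \cref{prop:avg}(3),
\[
\ex([U_0,K],U_1)\le\ex\bigl(\ov T_t,(\ov{W_0})_{2t}\bigr)=O_i(r).
\]
For $1\le j<i$, the subgroup $[U_j,K]$ lies in the average of $[W_{j-1},M]$ with parameter $(2j+1)t$. Its excess over $U_{j+1}=(\ov{W_j})_{(2j+2)t}$ is therefore $O_i(r)$, again by \eqref{eq:ind} and \cref{prop:avg}(3).
\end{proof}

\begin{proposition}\label{prop:lie}
Suppose that $\P([x_0,\dots,x_k]=0)\ge e^{-r}$ in $L$. Then $L$ has a descent of depth $\binom{k+1}2$ and cost $O_k(r)$ that ends in $0$ and consists of $\Aut(L)$-invariant subgroups.
\end{proposition}

\begin{proof}
Apply \cref{lem:level} with $U=L$ and $i=k$, and then \cref{lem:descent}(2) with $X_j=U_j$. This gives a descent of the stated depth and cost that ends in $0$. Move it by a random automorphism, and apply \cref{lem:descent}(3) with $t=1/2$.
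\end{proof}

\section{Nilpotent groups}\label{sec:nilp}

Fix $k\ge1$ and, with the notation of \cref{prop:solv}, put
\[
d=\binom{k+1}2,\qquad c_k=c(2d,k),\qquad n=c_k+1.
\]
The aim of this section is to lower the class of a nilpotent group whenever it exceeds $c_k$.

\begin{proposition}\label{prop:class}
If $G$ is nilpotent of class $c>c_k$, then $G$ has a normal subgroup of class less than $c$ and log-index $O_k(\delta_k(G))$.
\end{proposition}

\subsection{Removing small factors}

The next lemma is a version for normal subgroups of an argument of Thompson~\cite{Thompson}.

\begin{lemma}\label{lem:thompson}
Let $A$ be a normal subgroup of a nilpotent group $G$. Then $A$ contains a normal subgroup $B$ of $G$ of class at most two with $|A:B|\le|A'|$.
\end{lemma}

\begin{proof}
Choose $B\le A$ normal in $G$ and minimal subject to $|B:B'|\ge|A:A'|$. Then $|A:B|\le|A'|$. Suppose that $\gamma_3(B)\ne1$, and choose $M\trianglelefteq G$ of prime index in $\gamma_3(B)$. The commutator induces a nontrivial pairing
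\[
B'\times B\longrightarrow\gamma_3(B)/M
\]
that is multiplicative in each variable. Its kernels $E\le B'$ and $D\le B$ are normal in $G$, and $|B':E|=|B:D|>1$. Since $[D,B,D]\le[B',D]\le M$, the three subgroups lemma gives $[D',B]\le M$. Thus $D'\le E$, and $|D:D'|\ge|D|/|E|=|B:B'|$. This contradicts the minimality of $B$.
\end{proof}

\begin{corollary}\label{cor:small}
Let $B_0,\dots,B_d=1$ be normal subgroups of a nilpotent group $G$, with $\ex(G,B_0)\le x$ and $\ex(B_{s-1}',B_s)\le x$ for $1\le s\le d$. Then $G$ has a subgroup of derived length at most $2d$ and log-index at most $(d+1)x$.
\end{corollary}

\begin{proof}
We construct, by downward induction on $s$, normal subgroups $D_s$ of derived length at most $2(d-s)$ with $\ex(B_s,D_s)\le(d-s)x$. Take $D_d=1$. Given $D_s$, we have $\ex(B_{s-1}',D_s)\le(d-s+1)x$. Apply \cref{lem:thompson} to the subgroup $B_{s-1}D_s/D_s$ of $G/D_s$, and call the result $D_{s-1}/D_s$. The subgroup $D_0$ is the one required.
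\end{proof}

\subsection{A polarized Lie ring and its group}

Let $G$ be nilpotent, and write $\gamma_j=\gamma_j(G)$. Let $\bigoplus_jL_j$, with $L_j=\gamma_j/\gamma_{j+1}$, be the associated Lie ring. We cannot apply \cref{prop:lie} to it directly, since its invariant subgroups need not be ideals. We therefore polarize. Below, $I$ and $J$ run over the nonempty subsets of $\{1,\dots,n\}$. Define the Lie ring
\begin{equation}\label{eq:polar}
\widetilde L=\bigoplus_IL_{|I|}\,\varepsilon_I,\qquad
[x\varepsilon_I,y\varepsilon_J]=
\begin{cases}
[x,y]\,\varepsilon_{I\cup J}&I\cap J=\emptyset,\\
0&\text{otherwise}.
\end{cases}
\end{equation}
A subgroup of $\widetilde L$ is \emph{homogeneous} if it is the sum of its intersections with the summands. Order the subsets by the weight $w(I)=\sum_{i\in I}2^i$. This weight is injective, increasing under inclusion, and additive on disjoint unions.

\begin{lemma}\label{lem:ideals}
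The Lie ring $\widetilde L$ has a descent of depth $d$ and cost $O_k(\delta_k(G))$ that ends in $0$ and consists of homogeneous ideals.
\end{lemma}

\begin{proof}
For $u_0,\dots,u_k\in\widetilde L$, the bracket $[u_0,\dots,u_k]$ is a sum of at most $2^{n(k+1)}$ multi-additive terms, one for each choice of a component of every $u_i$. Applying \cref{lem:pos}(2) to terms of the lower central series shows that each term vanishes with probability at least $d_k(G)$. By \cref{lem:mix}(2), the hypothesis of \cref{prop:lie} holds with $r=2^{n(k+1)}\delta_k(G)$. We obtain a descent that ends in $0$ and consists of $\Aut(\widetilde L)$-invariant subgroups.

The derivation $D=\ad(x\varepsilon_I)$ satisfies $D^2=0$ and $[Du,Dv]=0$. So $1+D$ is an automorphism, and the terms of the descent are ideals.

For a subgroup $B$, let $\ini(B)$ be spanned by the components of lowest weight of the elements of $B$. Then $\ini(B)$ is homogeneous and $|\ini(B)|=|B|$. The bracket of the lowest components of $u$ and $v$ is either zero or the lowest component of $[u,v]$. Hence $[\ini(A),\ini(B)]\le\ini([A,B])$. Moreover,
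\[
\ex(\ini(A),\ini(B))\le\log|\ini(A+B):\ini(B)|=\ex(A,B).
\]
So applying $\ini$ to our descent gives a descent of the same cost, consisting of homogeneous ideals.
\end{proof}

We now realize $\widetilde L$ by a group, using the cube construction of Host and Kra~\cite{HK}. Regard $G^{2^n}$ as the group of $G$-valued functions on the subsets of $\{1,\dots,n\}$. Let $g^{(I)}$ be the function that equals $g$ on the supersets of $I$ and $1$ elsewhere. Then
\[
[g^{(I)},h^{(J)}]=[g,h]^{(I\cup J)}.
\]
Let $P$ be generated by the elements $g^{(I)}$ with $g\in\gamma_{|I|}$, and let $P^+$ be generated by those with $g\in\gamma_{|I|+1}$. The commutator relation shows that $P^+\trianglelefteq P$. It also shows that, in either group, the generators of weight at least any given value generate a normal subgroup.

Every element of $P$ is therefore a product $\prod_Ig_I^{(I)}$, in order of increasing weight, with $g_I\in\gamma_{|I|}$. The $g_I$ are unique, as one sees by evaluating at the sets $I$ in turn. The same holds for $P^+$, with $g_I\in\gamma_{|I|+1}$.

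Put $\widetilde G=P/P^+$. For $x=g\gamma_{|I|+1}\in L_{|I|}$, let $x\varepsilon_I$ also denote the image of $g^{(I)}$ in $\widetilde G$. Every element of $\widetilde G$ is uniquely an ordered product $\prod_Ix_I\varepsilon_I$. The group commutators of the factors are given by the rule \eqref{eq:polar}, with $1$ in place of $0$. The group $\widetilde G$ is nilpotent, and \cref{lem:pos}(3) gives
\begin{equation}\label{eq:cube}
\delta_k(\widetilde G)\le\delta_k(G^{2^n})=2^n\delta_k(G).
\end{equation}

For a homogeneous ideal $B$ of $\widetilde L$, let $\widehat B\le\widetilde G$ be generated by the elements $x\varepsilon_I\in B$. By the commutator rule, $\widehat B$ is normal and consists of the ordered products of such elements. Thus $|\widehat B|=|B|$. Furthermore, $\widehat A\widehat B=\widehat{A+B}$ and $(\widehat B)'\le\widehat{[B,B]}$.

\subsection{Proof of \cref{prop:class}}

Let $B_0,\dots,B_d$ be the descent of \cref{lem:ideals}. By the last paragraph, the subgroups $\widehat{B_s}$ of $\widetilde G$ satisfy the hypothesis of \cref{cor:small} with $x=O_k(\delta_k(G))$. So $\widetilde G$ has a subgroup of derived length at most $2d$ and log-index $O_k(\delta_k(G))$. By \cref{prop:solv} and \eqref{eq:cube}, this subgroup contains a subgroup $\widetilde H$ of class at most $c(2d,k)=n-1$, whose log-index in $\widetilde G$ is still $O_k(\delta_k(G))$.

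Each map $x\mapsto x\varepsilon_{\{i\}}$ is a homomorphism $L_1\to\widetilde G$. Therefore
\[
V=\{x\in L_1:x\varepsilon_{\{i\}}\in\widetilde H\text{ for }1\le i\le n\}
\]
is a subgroup of $L_1$ of log-index $O_k(\delta_k(G))$. For $x_1,\dots,x_n\in V$, we have in $\widetilde G$
\[
[x_1,\dots,x_n]\,\varepsilon_{\{1,\dots,n\}}=[x_1\varepsilon_{\{1\}},\dots,x_n\varepsilon_{\{n\}}]=1.
\]
Hence every left-normed Lie bracket of $n$ or more elements of $V$ is zero.

Let $H$ be the preimage of $V$ in $G$, which is a normal subgroup. As $\gamma_{c+1}=1$, a commutator of $c$ elements of $H$ equals the Lie bracket of their images, computed in $L_c=\gamma_c$. Since $c\ge n$, this bracket is zero. So $\gamma_c(H)=1$. \qed

\medskip

Now start from \cref{prop:solv}, and apply \cref{prop:class} and \cref{cor:char} alternately until the class is at most $c_k$. For groups of derived length at most $D$, the number of rounds is at most $c(D,k)$. By \cref{lem:pos}(3), the value of $\delta_k$ does not increase along the way. This proves the following.

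\begin{corollary}\label{cor:uniform}
Every solvable group $G$ of derived length at most $D$ has a characteristic nilpotent subgroup of class at most $c_k$ and log-index $O_{D,k}(\delta_k(G))$.
\end{corollary}

\section{Arbitrary finite groups}\label{sec:all}

Let $R(G)$ be the solvable radical of $G$. We bound the index separately below and above $R(G)$.

\subsection{The solvable radical}

The class in \cref{cor:uniform} does not depend on $D$. This allows us to remove the restriction on the derived length.

\begin{theorem}\label{thm:radical}
Every finite group $G$ has a normal nilpotent subgroup $N$ of class at most $c_k$ with $\log|R(G):N|=O_k(\delta_k(G))$.
\end{theorem}

\begin{proof}
Let $N_0=1$. Given $N_j$, let $N_{j+1}/N_j$ have the largest order among the normal nilpotent subgroups of $G/N_j$ of class at most $c_k$. This series increases until it reaches $R(G)$, and is constant from then on.

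The group $S_j=N_{j+2}/N_j$ has derived length at most $2c_k$. By \cref{cor:uniform}, it has a characteristic subgroup of class at most $c_k$ and log-index at most $C\delta_k(S_j)$, where $C$ depends only on $k$. That subgroup is normal in $G/N_j$, so its order is at most $|N_{j+1}:N_j|$. Hence
\[
\log|N_{j+2}:N_{j+1}|\le C\,\delta_k(S_j).
\]
By \cref{thm:super} and \cref{lem:pos}(3), the sum of $\delta_k(S_j)$ over even $j$ is at most $\delta_k(G)$, and so is the sum over odd $j$. Therefore $\log|R(G):N_1|\le2C\delta_k(G)$, and we take $N=N_1$.
\end{proof}

\subsection{The nonsolvable part}

We use three published results, of which the first two depend on the classification.

\begin{theorem}\label{thm:cited}
\leavevmode
\begin{enumerate}
\item \textup{(Larsen--Shalev~\cite{LS})} For every nontrivial word $w$ there is $\eta>0$ such that, in every sufficiently large nonabelian finite simple group $S$, the probability that $w=1$ is at most $|S|^{-\eta}$.
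\item \textup{(Aschbacher--Guralnick~\cite{AG})} Every finite simple group $S$ is generated by two elements. In particular, $|\Aut(S)|\le|S|^2$.
\item \textup{(Dixon~\cite{Dixon})} A solvable permutation group of degree $t$ has order at most $24^{(t-1)/3}<3^t$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:top}
For every finite group $G$, we have $\log|G:R(G)|=O_k(\delta_k(G))$.
\end{proposition}

\begin{proof}
Let $a(G)$ be the product of the orders of the nonabelian composition factors of $G$. Every nonabelian simple group $S$ has $d_k(S)<1$. After decreasing $\eta$, \cref{thm:cited}(1) thus gives $\delta_k(S)\ge\eta\log|S|$ for all such $S$. By \cref{thm:super}, we get $\delta_k(G)\ge\eta\log a(G)$.

It remains to show that $|G:R(G)|\le a(G)^3$, which we do by induction on $|G|$. We may assume that $R(G)=1$ and $G\ne1$. Let $S=S_1\times\dots\times S_t$ be the socle of $G$, and let $P$ be the permutation group that $G$ induces on the simple factors. The kernel of this action embeds in $\prod_i\Aut(S_i)$, so its order is at most $|S|^2$. By induction and \cref{thm:cited}(3), we have $|P|\le3^ta(P)^3\le|S|\,a(P)^3$. Hence $|G|\le(|S|\,a(P))^3\le a(G)^3$.
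\end{proof}

\subsection{Proof of \cref{thm:main}}

By \cref{thm:radical} and \cref{prop:top}, the group $G$ has a normal nilpotent subgroup of class at most $c_k$ and log-index $O_k(\delta_k(G))$. By \cref{cor:char}, it has a characteristic subgroup $H$ with the same properties. This says that $|G:H|\le d_k(G)^{-C_k}$ for a constant $C_k$ depending only on $k$. The second inequality of the theorem follows from \eqref{eq:sandwich}. \qed

\end{document}
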